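\documentclass[11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem,a4,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem*{question*}{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cW}{\mathcal W}
\newcommand{\tX}{\widetilde X}
\newcommand{\om}{\omega}
\newcommand{\homega}{\widehat\omega}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\up}{\overline\psi}
\newcommand{\lo}{\underline\psi}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\title[Smoothing K\"ahler-Einstein cusps]{Smoothing K\"ahler-Einstein cusps, Tian-Yau bubbles, and the Weil-Petersson metric}
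\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X_t$ be a family of canonically polarized manifolds of dimension $n\ge2$ whose stable limit has an isolated singularity resolved by a smooth Calabi-Yau divisor, for instance a simple elliptic point. We prove that near this point the K\"ahler-Einstein metrics form a long Calabi neck, closed by the Tian-Yau metric of a Fano variety extracted from the family. This was known for one family of sextic surfaces; our result holds in every dimension and for every smoothing. When the Fano varieties are smooth, we deduce the exact leading term of the Weil-Petersson metric, extending the formula of Masur and Wolpert for nodal curves.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $\pi:\cX\to B$ be a stable family over a smooth algebraic curve, with local parameter $t$ at a point $0\in B$. This means that $\pi$ is flat and projective, that $K_\cX$ is $\Q$-Cartier and relatively ample, and that the fibers $X_t$ are semi-log canonical. We assume that $X_t$ is smooth of dimension $n$ for $t\ne0$, so that it carries a unique K\"ahler metric with
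\[\Ric\om_t=-\om_t.\]
By work of Song \cite{So} and Song-Sturm-Wang \cite{SSW}, these metrics converge on the regular part of $X_0$, and the non-klt points of $X_0$ are pushed to infinity. The topology of the Milnor fiber of such a point is therefore lost in the limit. For $n=1$ the missing piece is a hyperbolic collar. In higher dimension it is a collapsing region with unbounded curvature.

From now on $n\ge2$. We call $x\in X_0$ a \emph{Calabi-Yau point of type $(D,L)$} if it is an isolated normal singularity with a resolution $\tX\to X_0$ near $x$ such that the exceptional set is a smooth irreducible divisor $D$, the bundle $L=N_{D/\tX}^{-1}$ is ample, and $K_{\tX}+D$ is trivial near $D$. Examples are the simple elliptic surface singularities, the cones over Calabi-Yau manifolds, and the ordinary points of multiplicity $n+1$ on a hypersurface.

\begin{question*}
Let $x\in X_0$ be a Calabi-Yau point. What is the geometry of $(X_t,\om_t)$ near $x$ as $t\to0$? Does a Tian-Yau space always bubble off?
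\end{question*}

Recall that the Tian-Yau metric \cite{TY} is a complete Ricci flat metric on the complement of a smooth anticanonical divisor in a Fano manifold. Biquard and Guenancia \cite{BG} studied two degenerations of conical K\"ahler-Einstein metrics with the Calabi ansatz. In negative curvature, the ansatz cuts off a cusp. In positive curvature, it ends with a horn which can be closed by a rescaled Tian-Yau space. Fu, Hein and Jiang \cite{FHJ} used a horn in negative curvature to answer the question, by a gluing construction, for one family of sextic surfaces in $\mathbb P^3$. Recently Li, Liu and Viaclovsky \cite{LLV} found the same picture in all dimensions for a noncompact problem, namely the Cheng-Yau metrics of large domains in a smooth Tian-Yau space. To our knowledge, the sextics of \cite{FHJ} are the only compact family for which the answer was known. We give it for all families.

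\medskip
\noindent{\bf The K\"ahler-Einstein metric.}

\noindent
Let $U:[0,1)\to\mathbb R$ be the increasing solution of $(U')^{n-1}U''=e^U$ with $U'(0)=0$ which blows up at $1$, and set $\kappa=\pi/\sin\frac{\pi}{n+1}$.

\begin{bigthm}\label{thmA}
Let $x\in X_0$ be a Calabi-Yau point of type $(D,L)$. After a finite base change, there is a modification $\cY\to\cX$ replacing $x$ by a Fano variety $E$ with at most isolated canonical singularities, which contains $D$ in its smooth locus as an anticanonical divisor with normal bundle $L$. Moreover, there is an integer $k\ge1$ such that the following holds, with
\[T=-k\log|t|^2,\qquad \ep=\Big(\frac{\kappa^{n+1}}{n+1}\Big)^{\frac1n}\,T^{-1-\frac1n}.\]
\begin{enumerate}
\item As $t\to0$, the metrics $\ep^{-1}\om_t$ converge in $C^\infty_{\rm loc}$ on the regular part of $E\setminus D$ to its Tian-Yau metric $\om_{\rm TY}$.
\item Let $\tau$ be the logarithmic height function of \textsection\ref{ss:MA}. There are constants $R,C$ such that, for small $t$, one has on the whole neck $\{R\le\tau\le T-R\}\subset X_t$
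\[\big|\om_t-\ddb\,U(\tau/T)\big|_{\om_t}\le\frac{C}{\min(\tau,T-\tau)}.\]
\end{enumerate}
\end{bigthm}

Let us comment on this statement.
\begin{enumerate}[label=$(\roman*)$]
\item The sets where $\tau$ is bounded converge to compact subsets of $E\setminus D$, and those where $T-\tau$ is bounded converge to compact subsets of $X_0\setminus\{x\}$. So if $E$ is smooth, the metric is described everywhere near $x$ up to a factor $1+o(1)$. Derivative estimates are in Theorem~\ref{neck}.
\item No genericity is assumed, and $E$ may be singular. The Tian-Yau metric is then understood as in \textsection\ref{ss:TY}, and our proof constructs it. We do not study the smaller bubbles which form at the singular points of $E$.
\item Consider hypersurfaces of degree at least $n+3$ with local equation $F(z)+O(|z|^{n+2})=t^{n+1}$, where $F$ is a nonsingular form of degree $n+1$ on $\C^{n+1}$. Then $\cY$ is the blow-up of the origin, $k=1$ and $E=\{F(z)=z_0^{n+1}\}\subset\mathbb P^{n+1}$. The setting of \cite{FHJ} is $n=2$ and degree $6$.
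\end{enumerate}

\medskip
\noindent{\bf The Weil-Petersson metric.}

\noindent
The Weil-Petersson norm of a tangent vector to $B$ is given by $\int_{X_t}|A|^2\om_t^n$, where $A$ is the harmonic representative of its Kodaira-Spencer class. For curves acquiring a node $z_1z_2=t$, one has $\|t\partial_t\|^2_{\rm WP}\sim\pi^3(-\log|t|)^{-3}$, cf \cite{Ma,Wo}. Tian \cite{Ti} and Ruan \cite{Ru} proved an upper bound of the same order for normal crossing degenerations in any dimension. At Calabi-Yau points the order is different, and we can compute the constant.

\begin{bigthm}\label{thmB}
Assume that the singularities of $X_0$ are Calabi-Yau points $x_1,\dots,x_r$, $r\ge1$, with data $(D_i,L_i,E_i,k_i)$ as in Theorem~\ref{thmA}, and that each $E_i$ is smooth. Then, as $t\to0$,
\[\|t\partial_t\|^2_{\rm WP}\sim\frac{n(2\pi)^n\kappa^{n+1}}{(-\log|t|^2)^{n+2}}\;\sum_{i=1}^r\frac{(L_i^{n-1})}{k_i^n}.\]
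\end{bigthm}

If one formally sets $n=1$ and views the two halves of a collar as two necks with $k_i=\frac12$ and $(L_i^0)=1$, one recovers the constant $\pi^3$ above.

\medskip
\noindent{\bf Strategy of the proof.}

\noindent
The geometric idea comes from \cite{BG}. One stretches a fixed solution of the Calabi ansatz, and a Tian-Yau space appears where its derivative vanishes. Here $1/T$ plays the role of the cone angle. We also follow \cite{BG} in comparing potentials by the maximum principle (see also \cite{DFS}), and in working at the scale where only the circles collapse. The profile $U$ is that of the neck in \cite{FHJ}.

We do not glue, and we invert no linear operator. The minimal model program provides $E$ in \textsection\ref{s:setup}. In \textsection\ref{s:C0}, shifted copies of the model serve as barriers. They determine the potential up to $O(1/T)$, which is much larger than the size $\ep$ of the bubble. However, they also show that the oscillation of the potential on the level sets of $\tau$ can hardly increase as one moves towards $E$. In \textsection\ref{s:neck} we prove that it actually drops by a definite amount at each step. This propagates the control from one end of the neck to the other, and Savin's small perturbation theorem \cite{Sa} turns it into a control of the metric. The use of that theorem for collapsing K\"ahler metrics is due to Y.~Li \cite{Li}. Near $E$ we only need one $L^\infty$ estimate, which is why singularities are allowed. Theorem~\ref{thmB} is then reduced to a one-dimensional variational problem.

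\section{Degenerations with a Calabi-Yau point}\label{s:setup}

We write $A\lesssim A'$ or $A=O(A')$ if $|A|\le CA'$ with $C$ independent of $t$ and of the point considered, and $A\approx A'$ if this holds both ways. The parameter $t\neq0$ is always small, in terms of all constants chosen before.

\subsection{The Fano variety}
We use the terminology of \cite{Ko,KM}. An lc place is a divisorial valuation with log discrepancy zero. Near $x$, the variety $X_0$ has exactly one lc place, namely $D$.

\begin{prop}\label{model}
After a finite base change, there is a projective birational morphism $g:\cY\to\cX$, which is an isomorphism away from $x$, such that $E=g^{-1}(x)$ is a prime divisor and the following holds near $E$.
\begin{enumerate}[label=(\alph*)]
\item $K_\cY=g^*K_\cX$ is Cartier, $-E$ is $\Q$-Cartier and $g$-ample, and the central fiber is $\tX+E$, with $\tX\cap E=D$.
\item Along $D$, the space $\cY$ has analytic charts $\{z_1z_2=t^k\}\times\C^{n-1}_w$ in which $E=\{z_1=t=0\}$ and $\tX=\{z_2=t=0\}$.
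\item $E$ is normal, $(E,D)$ is plt, $K_E+D\sim0$, and $D$ is an ample Cartier divisor on $E$ with normal bundle $L$.
\end{enumerate}
\end{prop}

In particular $E$ has canonical singularities. They are disjoint from the ample divisor $D$, hence isolated.

\begin{proof}
We shrink $\cX$ so that $\pi$ is smooth away from $x$. By inversion of adjunction, $(\cX,X_0)$ is log canonical after any base change. So $\cX$ is canonical, hence Cohen-Macaulay. It is Gorenstein because $X_0$ is.

\smallskip\noindent
\textbf{Step 1. Choice of the divisor.}
After a base change, take a semistable resolution and run the minimal model program over $\cX$ \cite{BCHM}. We get a crepant model $(\cW,W_0)$ which is dlt, with $W_0$ reduced. The components of $W_0$ are the strict transform $X'$ of $X_0$ and projective varieties lying over $x$. Each is a dlt pair by adjunction, and its lc centers are the smaller strata of $W_0$ that it contains \cite[\textsection4.2]{Ko}. Since $X_0$ has one lc place, $X'$ contains exactly one such stratum $D_1$, which is a divisor in $X'$. Let $E_1$ be the other component through $D_1$.

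If a projective dlt pair with $K+\Delta\sim_\Q0$ has disconnected reduced boundary, then it is plt and this boundary has exactly two components \cite[Prop.~5.1]{KK}. Now $D_1$ is a connected component of the reduced boundary of $E_1$. So either it is the only one, or there is exactly one other, $D_2$, which contains no smaller stratum and leads to a component $E_2$. Continuing in this way, we never return to a component already visited. We thus reach a component $E_l$ whose adjoint pair has exactly one lc place.

By \cite[Cor.~1.4.3]{BCHM}, followed by passage to an ample model, there is $g:\cY\to\cX$ whose only exceptional divisor $E$ is the transform of $E_l$, with $-E$ relatively ample. It is crepant, and its central fiber $Y_0=X''+E$ is reduced and nodal in codimension one. Both components are $\Q$-Cartier in a canonical variety, hence Cohen-Macaulay \cite[Cor.~5.25]{KM}. So $X''$ is normal. The exceptional divisors of $X''\to X_0$ are the components of $X''\cap E$, which are lc places. Thus $D$ is the only one, $-D$ is relatively ample, and $X''=\tX$. This proves (a).

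\smallskip\noindent
\textbf{Step 2. The local equation.}
At a general point of $D$, the family is a smoothing of a node, so (b) holds for some $k$. At an arbitrary point of $D$, let $\cY'\to\cY$ be the local index one cover of the divisor $\tX$. The preimage $\tX'$ of $\tX$ is a Cohen-Macaulay Cartier divisor, \'etale over $\tX\setminus D$. Over a general point of $D$, the cover is a union of copies of
\[(z_1',z_2',w)\longmapsto(z_1,z_2,t,w)=(z_1'^k,z_2'^k,z_1'z_2',w).\]
So $\tX'$ is normal. As $\tX$ and $D$ are smooth, $\tX'$ is the smooth cyclic cover of degree $k$ branched along $D$. Hence $\cY'$ is smooth. Let $z_2'$ be an equation of $\tX'$ which is an eigenfunction of the Galois group, and set $z_1'=t/z_2'$. Then $z_1'$ restricts on $\tX'$ to a reduced equation of the ramification divisor. So $z'_1,z_2'$ and invariant functions $w$ form a coordinate system. The group acts on $z_1',z_2'$ by inverse primitive characters, and (b) follows.

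\smallskip\noindent
\textbf{Step 3. The singularities of $E$.}
The normalization of $E$, with its different, is crepant birational to the adjoint pair of $E_l$. So $D$ is its only lc place. In particular $E$ has no node in codimension one, and it is normal. The different is an integral divisor, hence equal to $D$. Finally $\mathcal O_E(D)=\mathcal O(-kE)|_E$ is ample, and it restricts to $L$ on $D$.
\end{proof}

\subsection{The Monge-Amp\`ere equation}\label{ss:MA}
Let $\theta\in2\pi c_1(L)$ be the Ricci flat K\"ahler form on $D$. A power of $\mathcal O(k\tX)\simeq\mathcal O(-kE)$ embeds a neighborhood of $E$ in some $\mathbb P^N\times\C^{N'}$. A positively curved metric on $\mathcal O(1)$ over a submanifold of $\mathbb P^N$ extends to a positively curved metric over $\mathbb P^N$ \cite[Prop.~2.1]{CGZ}. So $\mathcal O(k\tX)$ has a metric $h$ whose curvature $\Theta$ is the restriction of an ambient K\"ahler form, with $\Theta|_D=\theta$. Let $s_{k\tX}$ be its canonical section, and set
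\[\tau=-\log|s_{k\tX}|_h^2,\qquad\sigma=T-\tau,\qquad\rho=\min(\tau,\sigma).\]
For $R$ large, $\{\sigma\ge R\}$ is a compact neighborhood of $E$ and $\{\rho\ge R\}$ is a small neighborhood of $D$. We scale $h$ so that $\tau\ge1$, and we use the same notation for the traces of these sets on $X_t$. On $X_t$ we have $\ddb\tau=\Theta>0$.

Let $\Omega_t$ be the restriction to $X_t$ of a generator of $K_{\cX/B}$ near $x$, and let $\mu_t=c\,i^{n^2}\Omega_t\wedge\overline\Omega_t$ for a constant $c>0$. The function $\vp=\vp_t:=\log(\om_t^n/\mu_t)$ satisfies
\begin{equation}\label{MA}
\om_t=\ddb\vp,\qquad(\ddb\vp)^n=e^{\vp}\mu_t.
\end{equation}

In the charts of Proposition~\ref{model}, we use $\zeta=-\log z_2$ and $w$ as local coordinates on $X_t$. With $\delta=\frac1{2k}$, the functions $z_1,z_2,t$ are $O(e^{-\delta\rho})$. Hence, up to errors which are $O(e^{-\delta\rho})$ with all derivatives in $(\zeta,w)$, the function $\tau$ is the sum of $2\operatorname{Re}\zeta$ and of a local potential of $\theta$, and $\Omega_t$ is the product of $d\zeta$ with a holomorphic volume form on $D$. Since $\theta$ is Ricci flat, we can fix $c$ so that, for any function $\psi$ of $\tau$,
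\begin{equation}\label{radial}
(\ddb\psi)^n=\big(a\,\psi'^{\,n-1}\psi''+b\,\psi'^{\,n}\big)\mu_t,\qquad a=1+O(e^{-\delta\rho}),\quad b=O(e^{-\delta\rho}).
\end{equation}
Here $a\mu_t=n\,i\partial\tau\wedge\dbar\tau\wedge\Theta^{n-1}$ and $b\mu_t=\Theta^n$.

\subsection{Two rough estimates}
The first one is contained in \cite{So,SSW}. We include a short proof by cone metrics.

\begin{lem}\label{outer}
For each large $R$, the functions $\vp_t$ are uniformly bounded below on $\{\sigma=R\}$.
\end{lem}

\begin{proof}
A pluricanonical embedding gives a K\"ahler form $\om_{\rm FS}$ near $X_0$ in $\cX$ and volume forms $dV_t$ such that $\om_t=\om_{\rm FS}+\ddb u_t$ and $\om_t^n=e^{u_t}dV_t$. Take a log resolution of $(\cX,X_0)$ by blow-ups over the non-smooth locus of $\pi$, such that the strict transform of $X_0$ is smooth. Let $F$ be an effective integral divisor, supported on all the exceptional divisors $F_j$, with $-F$ relatively ample. For suitable metrics and small $\beta,c'>0$, the function
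\[v=\beta\log|s_F|^2+c'\sum|s_{F_j}|^{2\beta}\]
is such that $\om_{\rm FS}+\ddb v$ is a metric with cone angle $2\pi\beta$ along the $F_j$.

In a chart where $t=\prod_{j=0}^l z_j^{m_j}$, with remaining coordinates $w$, we may assume that $z_1,\dots,z_l$ define exceptional divisors. Log canonicity gives $dV_t\lesssim|\bigwedge_{j\ge1}\frac{dz_j}{z_j}\wedge dw|^2$. So on $X_t$ we have
\[(\om_{\rm FS}+\ddb v)^n\gtrsim\prod_{j\ge1}|z_j|^{2\beta}dV_t\gtrsim e^vdV_t.\]
The maximum principle gives $u_t\ge v-C$, and $\vp_t-u_t$ is bounded near $x$.
\end{proof}

\begin{lem}\label{core}
For each large $R$ there is $C_R$ such that, on $\{\tau\le R\}$,
\[\vp\ge\min_{\tau=R}\vp-C_R\max_{\tau\le R}e^{\vp/n}.\]
\end{lem}

\begin{proof}
By the comparison principle, it is enough to find uniformly bounded psh functions $v_t$ near $\{\tau\le R\}$ with $(\ddb v_t)^n\ge\mu_t$. If $E$ is smooth, a multiple of $\tau$ will do.

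At a singular point of $E$, a general linear projection $p$ gives a finite map $(p,t)$ from a small neighborhood $\mathcal V\subset\cY$ onto the product of the unit ball $\mathbb B\subset\C^n$ with a disc. Write $dp_1\wedge\dots\wedge dp_n=J\Omega_t$. The function $J$ is holomorphic on $\mathcal V$ and does not vanish identically on $E$. By inversion of adjunction, $(\mathcal V,E+\alpha\operatorname{div}J)$ is plt for small $\alpha>0$. On a log resolution we thus have locally
\[|J|^{-2\alpha}\Big|\Omega_t\wedge\frac{dt}t\Big|^2\approx\prod|z_j|^{2\alpha_j}\Big|\bigwedge\frac{dz_j}{z_j}\Big|^2,\]
where $\alpha_j>0$, except that $\alpha_j=0$ for the strict transform of $E$. On a fiber, we eliminate the variable of that divisor if it is present, and otherwise any variable dividing $t$. This shows that $\int_{X_t\cap\mathcal V}|J|^{-2\alpha}\mu_t$ is bounded. Hence the densities of $p_*\mu_t$ are bounded in $L^{1+\alpha}(\mathbb B)$.

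By Ko\l odziej's theorem \cite{Kol}, the equation $(\ddb f_t)^n=p_*\mu_t$ has a continuous psh solution vanishing on $\partial\mathbb B$, and $-C_1\le f_t\le0$ uniformly. We have $(\ddb\,p^*f_t)^n\ge\mu_t$. The psh function $\max(f_t,4C_1(|z|^2-\frac12))$ equals $f_t$ for $|z|^2\le\frac14$, and it is a fixed smooth function for $|z|^2\ge\frac12$. Cut it off in the latter region and pull it back by $p$. We get $v_t$ by summing over the singular points and adding a large multiple of $\tau$.
\end{proof}

\section{The Calabi ansatz}

\subsection{The profile}
By \eqref{radial}, the model equation is
\begin{equation}\label{ODE}
\psi'^{\,n-1}\psi''=e^\psi,\qquad\text{that is}\qquad\psi'^{\,n+1}=(n+1)e^\psi+{\rm cst}.
\end{equation}
A positive constant gives the cones of \cite[\textsection2]{BG} and zero gives the cusp. We need a negative constant. Define $U$ by
\[(n+1)e^{U(0)}=\kappa^{n+1},\qquad\kappa s=\int_0^{U(s)-U(0)}(e^x-1)^{-\frac1{n+1}}dx.\]
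Euler's beta integral gives
\[\int_0^\infty(e^x-1)^{-\frac1{n+1}}dx=\kappa,\qquad\int_0^\infty e^{-x}(e^x-1)^{-\frac1{n+1}}dx=\frac\kappa{n+1}.\]
So $U$ solves \eqref{ODE} on $(0,1)$, blows up at $1$, and
\begin{equation}\label{beta}
\int_0^1e^{-U}ds=\kappa^{-n-1}.
\end{equation}
Near $0$, the function $U-U(0)$ is analytic in $s^{1+\frac1n}$, with a simple zero. Near $1$, the function $e^{-U}$ is analytic in $(1-s)^{n+1}$, with a simple zero.

The stretched function $\psi_T(\tau)=U(\tau/T)-(n+1)\log T$ solves \eqref{ODE} on $(0,T)$, and $e^{\psi_T(0)}=\ep^n$. We set
\[\om_T=\ddb\psi_T(\tau),\qquad\lambda=\psi_T'.\]
The expansions of $U$ give
\begin{equation}\label{sizes}
\lambda\approx\begin{cases}\ep\tau^{1/n}&\text{if }\tau\le T/2,\\ 1/\sigma&\text{if }\tau\ge T/2,\end{cases}\qquad\psi_T''\approx\frac\lambda\rho,\qquad|\psi_T^{(j+1)}|\lesssim\frac\lambda{\rho^j}.
\end{equation}
In particular $\lambda\lesssim1/\sigma$. Moreover, locally smoothly in $\tau>0$,
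\begin{equation}\label{y0}
\ep^{-1}\big(\psi_T(\tau)-\psi_T(0)\big)\underset{T\to\infty}\longrightarrow y_0(\tau):=\tfrac1{n+1}(n\tau)^{1+\frac1n}.
\end{equation}

\subsection{Local geometry}\label{ss:slabs}
For $\om_T$, the divisor has size $\sqrt\lambda$ and the circles have size $\sqrt{\lambda/\rho}$. Fix a level $\tau_0$ at which $\rho_0=\rho(\tau_0)$ is large. Set $\lambda_0=\lambda(\tau_0)$ and
\[s=\frac{\tau-\tau_0}{\sqrt{\rho_0}},\qquad S(r)=\{|s|\le r\},\qquad\homega=\frac{\om_T}{\lambda_0}=\frac{\rho_0\psi_T''}{\lambda_0}\,i\partial s\wedge\dbar s+\frac{\psi_T'}{\lambda_0}\,\Theta.\]
Consider the coordinates $(\zeta/\sqrt{\rho_0},w)$, dilated by a fixed factor. They make each point of $S(2)$ the center of a \emph{chart}, by which we mean a local biholomorphism from the unit ball on which $s$ varies by at most $\frac12$. By \eqref{sizes}, the form $\homega$ is uniformly equivalent to the euclidean one in these charts, and all its derivatives are bounded.

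A chart winds about $\sqrt{\rho_0}$ times around the circles. So its Lebesgue measure corresponds, up to uniform constants, to $\nu=\sqrt{\rho_0}\,\homega^n$. The slab $S(1)$ is connected, and it is covered by a bounded number of images of balls of any fixed radius. By chaining the euclidean inequalities along these balls, we get a uniform Poincar\'e inequality on $(S(1),\homega)$. We also get a uniform weak Harnack inequality, cf \cite[Thm.~9.22]{GT}: there is $p>0$ such that if $f\ge0$ and $\tr_{\homega}\ddb f\le\eta$ on $S(2)$, with $\eta\ge0$, then
\begin{equation}\label{harnack}
\Big(\int_{S(1)}f^p\,\nu\Big)^{1/p}\lesssim\min_{S(1)}f+\eta.
\end{equation}
The same holds on $E\setminus D$ near $D$, with $y_0$ in place of $\psi_T$ and $\rho=\tau$.

\section{Comparison with the model potential}\label{s:C0}

From now on we write $u=\vp-\psi_T(\tau)$.

\begin{prop}\label{C0}
There is $R_1$ such that $|u|\lesssim1/\sigma$ on $\{\sigma\ge R_1\}$. Moreover, if $\rho_0\ge2R_1$ and $\tau_0^+=\tau_0+2\sqrt{\rho_0}$, then on the slab $S(2)$ around $\tau_0$ one has
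\begin{equation}\label{onesided}
\min_{\tau=\tau_0^+}u-\frac{C\lambda_0}{\sqrt{\rho_0}}\le u\le\max_{\tau=\tau_0^+}u+\frac{C\lambda_0}{\sqrt{\rho_0}}.
\end{equation}
\end{prop}

Note that \eqref{onesided} involves only one of the two boundary components of the slab.

\begin{proof}
\textbf{Step 1. Absorbing the errors.}
Let $\xi(\tau)=e^{-\delta\tau/2}+e^{-\delta\sigma/2}$, so that $|\xi'|\le\delta\xi/2$ and $\xi''=\delta^2\xi/4$. Let $\psi$ be an increasing solution of \eqref{ODE}, and let $q$ be the value of $\psi'/\psi''$ at $\tau\pm\xi$. By \eqref{radial},
\[\big(\ddb\psi(\tau\pm\xi)\big)^n=\Big[1\pm(n+1)\xi'\pm\tfrac14\delta^2q\,\xi+O\big((1+q)\xi^2\big)\Big]e^{\psi(\tau\pm\xi)}\mu_t.\]
Set $K=8(n+1)/\delta$, and note that $\xi'\ge\delta\xi/4$ when $\sigma\le T/4$. We can therefore fix $R_0$ such that, at every point of $\{\rho\ge R_0\}$ where $q\ge K$ or $\sigma\le T/4$,
\begin{equation}\label{subsuper}
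\big(\ddb\psi(\tau+\xi)\big)^n\ge e^{\psi(\tau+\xi)}\mu_t,\qquad\big(\ddb\psi(\tau-\xi)\big)^n\le e^{\psi(\tau-\xi)}\mu_t.
\end{equation}
By \eqref{sizes}, there is $K_1$ such that $\psi_{T'}'/\psi_{T'}''\ge K$ on $[K_1-1,T'-K_1]$ for all large $T'$. In the next two steps, $A$ is a large constant.

\smallskip\noindent
\textbf{Step 2. The upper barrier.}
For $\tau\ge A+K_1$, set $\up=\psi_{T-2A}(\tau-\xi-A)$. This function blows up at a level where $A-1<\sigma<A$. By \eqref{subsuper} it satisfies
\begin{equation}\label{super}
(\ddb\up)^n\le e^{\up}\mu_t.
\end{equation}
Its slope at $A+K_1$ is at most $C_1\ep$, with $C_1$ independent of $A$. We continue it to the left as a $C^1$ function, first by a parabola with second derivative $\ep/(8C_1^{n-1})$, and then by a constant beyond the vertex. The length of the parabolic piece is bounded independently of $A$. So for $A$ large, \eqref{radial} gives $(\ddb\up)^n\le\frac12\ep^n\mu_t$ on it, while $e^{\up}=(1+o(1))\ep^n$. Thus \eqref{super} holds on each of the three pieces.

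At an interior maximum of $\vp-\up$ we have $0<\ddb\vp\le\ddb\up$. At a junction this remains true with either one-sided Hessian, since $\up$ is $C^1$. By \eqref{MA} and \eqref{super}, we obtain $\vp\le\up$. In particular $e^\vp\le2\ep^n$ on $\{\tau\le R_0+1\}$, and Lemma~\ref{core} gives
\begin{equation}\label{coreeq}
\vp\ge\min_{\tau=R_0+1}\vp-C_2\ep\quad\text{on }\{\tau\le R_0+1\},
\end{equation}
with $C_2$ independent of $A$.

\smallskip\noindent
\textbf{Step 3. The lower barrier.}
On $\{\rho\ge R_0\}$, set $\lo=\psi_{T+2A}(\tau+\xi+A)$. This function is psh, and $(\ddb\lo)^n\ge e^{\lo}\mu_t$ by \eqref{subsuper}. On $\{\sigma=R_0\}$ we have $\lo\le C-(n+1)\log A$, which is less than $\vp$ for $A$ large by Lemma~\ref{outer}. At the other end,
\[\lo(R_0+1)-\lo(R_0)\gtrsim\ep A^{1/n},\]
which exceeds $C_2\ep$ for $A$ large. Together with \eqref{coreeq}, this gives
\begin{equation}\label{noinner}
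\min_{\tau=R_0}(\vp-\gamma\lo)>\min_{\tau=R_0+1}(\vp-\gamma\lo)\quad\text{for every }\gamma\ge1.
\end{equation}
Take $\gamma=1$. A negative minimum of $\vp-\lo$ would be interior, which \eqref{MA} forbids. So $\vp\ge\lo$.

\smallskip\noindent
\textbf{Step 4. Conclusion.}
We now fix $A$, and then $R_1\gg A$. We have
\[\partial_T\psi_T=-\frac{\tau\lambda+n+1}T=O(1/\sigma),\qquad\partial_T\psi_T'=-\frac{\lambda+\tau\psi_T''}T=O(\lambda/\rho).\]
By \eqref{sizes}, both barriers therefore differ from $\psi_T$ by $O(1/\sigma)$ when $\sigma\ge R_1$, and their derivatives differ from $\lambda$ by $O(\lambda/\rho)$ when $\rho\ge R_1$. With \eqref{coreeq}, this proves that $|u|\lesssim1/\sigma$.

On $\{\tau\le\tau_0^+\}$, both barriers are thus within $C_3/\rho_0$ of $\vp$, wherever they are defined. Set $\gamma=e^{C_3/\rho_0}$. At an interior maximum of $\vp-\gamma^{-1}\up$ we would have $e^\vp\le\gamma^{-n}e^{\up}<e^\vp$. So its maximum on $\{\tau\le\tau_0^+\}$ is attained on $\{\tau=\tau_0^+\}$. By the same argument and \eqref{noinner}, the minimum of $\vp-\gamma\lo$ on $\{R_0\le\tau\le\tau_0^+\}$ is attained there too. On $S(2)$, the derivatives of $\gamma^{-1}\up-\psi_T$ and $\gamma\lo-\psi_T$ are $O(\lambda_0/\rho_0)$, and $\tau$ varies by $4\sqrt{\rho_0}$. This gives \eqref{onesided}.
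\end{proof}

\section{Estimates on the collapsed neck}\label{s:neck}

In this section we prove the following statement, which contains the second part of Theorem~\ref{thmA}.

\begin{thm}\label{neck}
There is $R_2$ such that on $\{\rho\ge R_2\}$ one has, for all $j\ge0$,
\[\big|\nabla^j(\om_t-\om_T)\big|_{\om_T}\le C_j\,\rho^{-1}\lambda^{-j/2}.\]
Moreover $\osc_{S(1)}u\lesssim\lambda_0/\sqrt{\rho_0}$ whenever $\rho_0\ge R_2$.
\end{thm}

\subsection{Two local tools}
The first is a growth lemma in the style of Krylov-Safonov and Savin. It needs no bound on the unknown metric. The use of contact sets for the complex Monge-Amp\`ere equation follows \cite{Bl}.

\begin{lem}\label{growth}
There is $c_0\in(0,\frac14)$ with the following property. Let $v$ be smooth on $S(2)$, with $0\le v\le H$, $\homega+\ddb v>0$ and $\big|\log\big((\homega+\ddb v)^n/\homega^n\big)\big|\le\eta$. Then
\[\osc_{S(0)}v\le H-c_0\min(H,1)+\eta.\]
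\end{lem}

\begin{proof}
Set $r=c_0\min(H,1)$ and assume that the conclusion fails. Then $\eta<r$, and there are $x_\pm\in S(0)$ with $v(x_+)>H-r$ and $v(x_-)<r$. The constants below do not depend on $c_0$, provided it is small.

The arithmetic-geometric mean inequality gives $\tr_{\homega}\ddb v\ge-\eta$. Applying \eqref{harnack} to $H-v$, we get
\begin{equation}\label{small}
\nu\big(S(1)\cap\{v<H/2\}\big)\lesssim c_0^p.
\end{equation}

In the chart centered at $x_-$, let $f=v+2r|z|^2$. For every real linear form $\ell$ of norm less than $r$, the function $f-\ell$ is larger on the unit sphere than at $0$. So it has an interior minimum. Let $P$ be the set of these minimum points. On $P$ we have $D^2f\ge0$ and $v\le f<2r<H/2$, and the area formula gives
\[r^{2n}\lesssim\int_P\det D^2f.\]
At a point of $P$, the eigenvalues of $\homega+\ddb v$ with respect to $\homega$ are at least $1-Cr$, and their product is at most $e^r$. So they are at most $1+Cr$. Hence the trace of $D^2f$ is $O(r)$, and $\det D^2f\lesssim r^{2n}$. The measure of $P$ is therefore bounded below. This contradicts \eqref{small} if $c_0$ is small.
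\end{proof}

The second tool is Savin's theorem \cite[Thm.~1.1]{Sa}, in the following form. Let $v$ be a smooth solution in a chart of
\begin{equation}\label{local}
(\homega+\ddb v)^n=e^{\lambda_0v+f}\,\homega^n,\qquad\homega+\ddb v>0,
\end{equation}
where $0\le\lambda_0\le1$ and $\|f\|_{C^j}\le C_j/\rho_0$ for all $j$. If $\|v\|_{C^0}$ and $1/\rho_0$ are below a uniform threshold, then on the ball of radius $\frac12$
\begin{equation}\label{savin}
\|v\|_{C^j}\le C'_j\big(\|v\|_{C^0}+1/\rho_0\big).
\end{equation}
Savin treats $f=0$ and obtains a $C^{2,\alpha}$ bound. One reduces to that case by subtracting the small solution of the Dirichlet problem given by the inverse function theorem. The Schauder estimates then yield \eqref{savin}.

\subsection{Proof of Theorem~\ref{neck}}
We enlarge $R_2$ several times during the proof. Define
\[m(\tau_0)=\lambda_0^{-1}\osc_{\tau=\tau_0}u.\]
By Proposition~\ref{C0} and \eqref{sizes}, there is $C_*\ge1$ such that $m\le C_*$ on $[T/2,T-R_1]$.

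\smallskip\noindent
\textbf{Step 1. Propagation along the neck.}
By \eqref{onesided}, there is a constant $c_1=O(1/\rho_0)$ such that $v=(u-c_1)/\lambda_0$ satisfies on $S(2)$
\[0\le v\le H:=(1+C\rho_0^{-1/2})\,m(\tau_0^+)+C\rho_0^{-1/2}.\]
We have $\homega+\ddb v=\om_t/\lambda_0$. By \eqref{MA} and \eqref{radial}, the function $v$ solves \eqref{local} with $f=c_1-\log(a+b\psi_T'/\psi_T'')$. Also $\lambda_0v+f=O(1/\rho_0)$ by Proposition~\ref{C0}. So Lemma~\ref{growth} gives
\begin{equation}\label{rec}
m(\tau_0)\le H-c_0\min(H,1)+C/\rho_0.
\end{equation}
The right hand side increases with $H$. If $m(\tau_0^+)\le C_*$, it is at most $C_*-c_0+O(\rho_0^{-1/2})$, which is less than $C_*$ for $R_2$ large. Starting from $T/2$ and descending, we get $m\le C_*$ on $I=[R_2,T-R_2]$.

If $\tau_0$ and $\tau_0^+$ lie in $I$, we now have $H\le2C_*$. Then \eqref{rec} gives $m(\tau_0)\le(1-c_2)H+C/\rho_0$, with $c_2=c_0/(2C_*)$. Let $Q$ be the maximum of $\sqrt\rho\,m$ on $I$, attained at $\tau_0$. If $\tau_0^+\notin I$, then $Q\le C_*\sqrt{2R_2}$. Otherwise
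\[Q\le(1-c_2)(1+CR_2^{-1/2})\,Q+C.\]
For $R_2$ large, $Q$ is bounded in both cases. Hence $H\lesssim\rho_0^{-1/2}$, which is the last assertion of the theorem. By \eqref{savin}, applied around $\tau_0$ and the nearby levels, all derivatives of $v$ are $O(\rho_0^{-1/2})$ on $S(2)$.

\smallskip\noindent
\textbf{Step 2. Improving the rate.}
Let $\tau_0^\pm=\tau_0\pm2\sqrt{\rho_0}$. Let $\ell$ be the affine function of $s$ which equals the minimum of $v$ on each of the two levels $\tau_0^\pm$. Its slope is $O(\rho_0^{-1/2})$ and $\ddb s=\rho_0^{-1/2}\Theta$. So $\ddb\ell$ is $O(1/\rho_0)$ with all its derivatives. By Step~1, $\tilde v=v-\ell$ then solves an equation of the form \eqref{local}, whose exponent is $O(1/\rho_0)$.

Write this equation as $\mathcal L\tilde v=O(1/\rho_0)$, where $\mathcal L=\int_0^1\tr_{\homega+x\ddb\tilde v}\ddb\,dx$. The coefficients of $\mathcal L$ are close to those of $\tr_{\homega}\ddb$, so $\mathcal L(s^2)\gtrsim1$. Using the barrier $C(4-s^2)/\rho_0$, we obtain on $S(2)$
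\begin{equation}\label{two}
-C/\rho_0\le\tilde v\le(1+C\rho_0^{-1/2})\max_\pm m(\tau_0^\pm)+C/\rho_0.
\end{equation}
We apply Lemma~\ref{growth} to $\tilde v+C/\rho_0$, now with $H\le1$. For $R_2$ large it gives
\[m(\tau_0)\le(1-\tfrac12c_0)\max_\pm m(\tau_0^\pm)+C/\rho_0.\]
Looking at the maximum of $\rho\,m$ as in Step~1, we get $m\lesssim1/\rho$. By \eqref{two} and \eqref{savin}, all derivatives of $\tilde v$ are $O(1/\rho_0)$ on $S(1)$. Since $\om_t-\om_T=\lambda_0\,\ddb(\tilde v+\ell)$, the theorem follows. \qed

\section{Convergence to the Tian-Yau metric: proof of Theorem~\ref{thmA}}

\subsection{The Tian-Yau metric}\label{ss:TY}
Let $M=E\setminus D$, and let $\mu_0$ be the limit of $\mu_t$ on $M_{\rm reg}$. We call \emph{Tian-Yau potential} a locally bounded psh function $y$ on $M$ such that
\begin{enumerate}[label=$\bullet$]
\item $y$ is smooth on $M_{\rm reg}$ and $(\ddb y)^n=\mu_0$ there;
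\item near $D$, one has $\ddb y\approx\ddb y_0(\tau)$ and $|y|$ is bounded by a power of $\tau$.
\end{enumerate}
The metric $\om_{\rm TY}=\ddb y$ is then Ricci flat, and complete near $D$. When $E$ is smooth, the suitably scaled metric of \cite{TY} has such a potential, by the asymptotics in \cite{He} and \cite[\textsection3]{HSVZ}. The terminology is justified by the following lemma, proved by the classical hole-filling argument.

\begin{lem}\label{unique}
Two Tian-Yau potentials differ by a constant.
\end{lem}

\begin{proof}
Let $v=y-y'$ and $\Gamma=\sum_j(\ddb y)^j\wedge(\ddb y')^{n-1-j}$. We work on a resolution of $M$. The potentials are locally bounded, so these currents do not charge the exceptional set, $\ddb v\wedge\Gamma=0$, and we may integrate by parts. Set
\[\mathcal I(R)=\int_{\tau\le R}i\partial v\wedge\dbar v\wedge\Gamma.\]
Let $\chi(\tau)$ be a standard cut-off function, going from $1$ to $0$ across the slab $|\tau-R|\le\sqrt R$. For any constant $c$, we multiply the equation by $\chi^2(v-c)$ and obtain
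\[\mathcal I(R-\sqrt R)\le4\int(v-c)^2\,i\partial\chi\wedge\dbar\chi\wedge\Gamma.\]
With $c=0$, this shows that $\mathcal I$ grows at most polynomially. If $c$ is the mean of $v$ on the slab, the Poincar\'e inequality of \textsection\ref{ss:slabs} gives
\[\mathcal I(R-\sqrt R)\le C\big(\mathcal I(R+\sqrt R)-\mathcal I(R-\sqrt R)\big).\]
So either $\mathcal I\equiv0$, or $\mathcal I$ grows exponentially in $\sqrt R$. Hence $v$ is constant.
\end{proof}

\subsection{End of the proof}\label{ss:end}
It remains to prove the first part of Theorem~\ref{thmA}. Set
\[y_t=\ep^{-1}\big(\vp-\max_{\tau=R_2}\vp\big),\qquad\om_t'=\ddb y_t=\ep^{-1}\om_t.\]
Then $\om_t'^{\,n}=e^{\vp-\psi_T(0)}\mu_t$. By Proposition~\ref{C0}, the exponent tends to $0$ uniformly where $\tau$ is bounded. On $\{\tau\le R_2\}$ we have $-C\le y_t\le0$, by the maximum principle and Lemma~\ref{core}.

The bisectional curvature of $\Theta|_{X_t}$ is bounded above by that of the ambient metric, and $\Ric\om_t'=-\ep\om_t'$. So the Chern-Lu inequality gives, for some constant $C_1$,
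\[\Delta_{\om_t'}\big(\log\tr_{\om_t'}\Theta+C_1(\tau-y_t)\big)\ge\tr_{\om_t'}\Theta-C.\]
On $\{\tau=R_2\}$, the trace is bounded by Theorem~\ref{neck}. The maximum principle yields $\Theta\lesssim\om_t'$ on $\{\tau\le R_2\}$. Away from the singular points of $E$ we have $\mu_t\approx\Theta^n$ on this set, hence $\om_t'\approx\Theta$. The Evans-Krylov and Schauder estimates then bound all derivatives of $y_t$ there. For $\tau\ge R_2$, such bounds come from Theorem~\ref{neck}.

Thus every sequence $t\to0$ has a subsequence along which $y_t$ converges in $C^\infty_{\rm loc}(M_{\rm reg})$. The limit $y$ is bounded near the singular points, so it extends as a psh function to the normal variety $M$. It satisfies $(\ddb y)^n=\mu_0$. By Theorem~\ref{neck} and \eqref{y0}, the metrics $\ddb y$ and $\ddb y_0$ differ by a relative error $O(1/\tau)$. Summing the oscillation bound of that theorem over consecutive slabs, we also get $y-y_0=O(\tau^{1/n})$. So $y$ is a Tian-Yau potential. It is normalized by $\max_{\tau=R_2}y=0$, hence independent of the subsequence by Lemma~\ref{unique}. This proves Theorem~\ref{thmA}. \qed

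\section{The Weil-Petersson metric: proof of Theorem~\ref{thmB}}

We perform the modification of Proposition~\ref{model} at each $x_i$. The numbers $T_i$ are proportional, and we drop the index $i$ when working near one point. A \emph{lift} is a smooth section $V$ of $T^{1,0}\cY|_{X_t}$ which projects to $t\partial_t$. Since harmonic forms minimize the norm in their class,
\[\|t\partial_t\|_{\rm WP}^2=\min_V\int_{X_t}|\dbar V|^2\om_t^n.\]

Let $|\cdot|_0$ be a reference metric on $X_t$, uniformly equivalent to $|d\zeta|^2+|dw|^2$ near the $D_i$ and to a fixed smooth metric elsewhere. Away from the $E_i$, the metrics $\om_t$ converge smoothly \cite{So}. By Theorem~\ref{thmA}, they are therefore equivalent to $|\cdot|_0$ on all of $X_t$ up to powers of $T$. Finally, $\tau$ pushes $\mu_t$ forward to $\mathsf v\,(1+O(e^{-\delta\rho}))\,d\tau$, where
\[\mathsf v=2\pi n\int_D\theta^{n-1}=n(2\pi)^n(L^{n-1}).\]
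We have to show that the minimum is asymptotic to $\sum_i\mathsf v_ik_i^2\kappa^{n+1}T_i^{-n-2}$.

\smallskip\noindent
\textbf{Step 1. The upper bound.}
Near $E$, we have the holomorphic local lifts $t\partial_t+kz_1\partial_{z_1}$ in the charts along $D$, and $t\partial_t$ in product charts elsewhere. Such product charts exist because $E$ is smooth. These lifts map all functions into the ideal of $E$, and $z_2$ changes by a unit from one chart to another. So any two of them differ by $O(e^{-\delta\sigma})$ for $|\cdot|_0$, with derivatives. A partition of unity gives a lift $V_E$ such that $\dbar V_E$ and $V_E\tau$ are $O(e^{-\delta\sigma})$.

In the same way, the lifts $t\partial_t+kz_2\partial_{z_2}$ give a lift $V_X$ near $\tX$ such that $\dbar V_X$ and $V_X\tau+k$ are $O(e^{-\delta\tau})$. Away from the $E_i$ we have $\dbar V_X=O(t)$. On the neck, $Z=(V_E-V_X)/k$ is tangent to $X_t$ and equals $\partial_\zeta+O(e^{-\delta\rho})$. By Theorem~\ref{neck},
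\begin{equation}\label{Z}
|\partial\tau|\cdot|Z|=1+O(1/\rho).
\end{equation}

Let $\chi:[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. Define the global lift $V^0=V_E-k\chi(\tau/T)Z$, extended by $V_X$. Then
\[\dbar V^0=-\tfrac kT\chi'(\tau/T)\,\dbar\tau\otimes Z+O(e^{-cT})\]
for some $c>0$. By Proposition~\ref{C0}, the contribution of the neck to $\int|\dbar V^0|^2\om_t^n$ is
\[(1+o(1))\,\mathsf vk^2T^{-n-2}\int_0^1\chi'^2e^Uds,\]
and the rest of $X_t$ is negligible. The infimum of the last integral over $\chi$ is $(\int_0^1e^{-U})^{-1}$, which is $\kappa^{n+1}$ by \eqref{beta}. This proves the upper bound.

\smallskip\noindent
\textbf{Step 2. The minimizing lift at the two ends.}
Fix one function $\chi$. Let $V$ be the minimizing lift and set $W=V-V^0$, a vector field on $X_t$. Since $\Ric\om_t=-\om_t$, the Bochner formula reads $\|\dbar W\|^2=\|\nabla^{1,0}W\|^2+\|W\|^2$. By Step~1,
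\begin{equation}\label{bochner}
\int_{X_t}\big(|\nabla W|^2+|W|^2\big)\om_t^n\lesssim T^{-n-2}.
\end{equation}
We claim that
\begin{equation}\label{ends}
\int_{\rho\ge R_2}e^{-\delta\rho}\,|W|_0\,\mu_t\underset{t\to0}\longrightarrow0.
\end{equation}
For $\tau\ge T/2$, the measure $|W|_0^2\mu_t$ is bounded by a power of $\sigma$ times $|W|^2\om_t^n$. So this half of \eqref{ends} follows from \eqref{bochner}.

For $\tau\le T/2$, we use $\om_t'=\ep^{-1}\om_t$. The norm of $\nabla W$ is scale invariant and $\om_t^n\approx T^{-n-1}\mu_t$, so
\[\int_{\tau\le T/2}|\nabla W|^2\mu_t\lesssim1/T.\]
The space $(M,\om_{\rm TY})$ has no nonzero parallel vector field. Indeed, such a field would give a holomorphic $1$-form whose norm for $|\cdot|_0$ is bounded by a power of $\tau$. This form would have logarithmic poles along $D$. But logarithmic $1$-forms inject into $H^1(M,\C)$, which vanishes because $E$ is Fano and $D$ is irreducible and ample.

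The spaces of parallel fields on $\{\tau\le R\}$ are finite dimensional and decrease with $R$. So they vanish for some $R=R_3\ge R_2+1$. By Rellich's theorem and Theorem~\ref{thmA},
\[\int_{\tau\le R_3}|W|_{\om_t'}^2\mu_t\lesssim\int_{\tau\le R_3}|\nabla W|^2\mu_t\lesssim1/T.\]
On $\{\tau\le T/2\}$, the metrics $\om_t'$ and $|\cdot|_0$ are equivalent up to powers of $\tau$. We integrate the derivative of $|W|_{\om'_t}$ along the flow of $\operatorname{Re}Z$, which distorts $\mu_t$ by a bounded factor. This gives $\int_{j-1\le\tau\le j}|W|_0^2\mu_t\lesssim j^C/T$ for $R_3\le j\le T/2$, and \eqref{ends} follows.

\smallskip\noindent
\textbf{Step 3. The lower bound.}
On the neck, let $f=-V(\tau)/k$. Then
\[f=\chi(\tau/T)+O(e^{-\delta\rho})+O(|W|_0).\]
We have $\bar Z(V\tau)=\partial\tau(\dbar_{\bar Z}V)+\partial\dbar\tau(V,\bar Z)$. The form $\partial\dbar\tau$ is smooth on the ambient space, where $Z$ has length $O(e^{-\delta\rho})$. By \eqref{Z}, we get
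\[k|\bar Zf|\le(1+C/\rho)\,|\dbar V|+Ce^{-\delta\rho}(1+|W|_0).\]
Fix $R\ge R_2$. Let $\eta(\tau)$ be a cut-off function which vanishes for $\rho\le R$ and equals $1$ for $\rho\ge R+1$. Stokes' theorem gives
\[\int\eta'\,(\bar Z\tau)\,f\,\mu_t+\int\eta\,\bar Zf\,\mu_t=-\int\eta f\operatorname{div}_{\mu_t}(\bar Z)\,\mu_t.\]
Both $\bar Z\tau-1$ and the divergence are $O(e^{-\delta\rho})$. By \eqref{ends}, the first integral is $-\mathsf v+O(e^{-\delta R})+o(1)$, and the right hand side is $O(e^{-\delta R})+o(1)$. Therefore
\[k\mathsf v\,\big(1-C/R-o(1)\big)\le\int_{\rho\ge R}|\dbar V|\,\mu_t\le\Big(\int_{\rho\ge R}|\dbar V|^2\om_t^n\Big)^{\frac12}\Big(\int_{\rho\ge R}e^{-\vp}\mu_t\Big)^{\frac12}.\]
By Proposition~\ref{C0} and \eqref{beta}, the last integral is at most $(1+C/R)\,\mathsf v\,\kappa^{-n-1}T^{n+2}$. So
\[\int_{\rho\ge R}|\dbar V|^2\om_t^n\ge\big(1-C/R-o(1)\big)\,\mathsf vk^2\kappa^{n+1}T^{-n-2}.\]
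We sum over the necks, which are disjoint, and we let $t\to0$ and then $R\to\infty$. This proves Theorem~\ref{thmB}. \qed

\end{document}
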